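# Global Convergence of the EM Algorithm for One-Parameter Mixtures, with Application to Longitudinal Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mixture regression models for repeated measurements are usually fitted by the EM algorithm, often with more components than are needed. We ask whether the iteration finds the true mixture. Suppose that the latent classes differ through a scalar effect on normal, Poisson or binary responses. We prove that population EM converges to the true mixing distribution from *every* starting value that has at least as many distinct components as the truth. The number of components is arbitrary, and no separation is assumed. The population likelihood has no spurious local maximum, so the known one-dimensional counterexamples depend on holding the mixing proportions fixed. For vector effects, we prove global convergence for an arbitrary two-component normal mixture, and we construct a planar mixture that can trap EM however many components are fitted. With sampled data, one run for each candidate order yields a consistent estimate of the order and the global maximum likelihood estimator. A projection step gives consistent order selection and efficient estimation for linear mixture regressions of any dimension, with balanced or unbalanced designs.

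## 1. Introduction

Patients followed over time often fall into unobserved groups with different courses of disease. In their analysis of the Mayo Clinic trial on primary biliary cirrhosis, Xu, Peng and Huang (2017) started an EM-type algorithm with ten components and ended with two groups of very different prognosis. The strategy of starting with too many components goes back at least to Figueiredo and Jain (2002); see also Huang, Peng and Zhang (2017). Its reliability depends on whether the algorithm can settle on a wrong mixture.

The theory of order selection does not answer this question. Keribin (2000) studies the global maximizer of a penalized likelihood. Xu, Peng and Huang (2017) study a local maximizer near the truth, and leave the convergence of their algorithm for future work. The classical theory of EM (Dempster, Laird and Rubin, 1977; Wu, 1983) shows that limit points are stationary. The guarantees of Balakrishnan, Wainwright and Yu (2017) require a good starting value.

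Global convergence is known in a few situations. Xu, Hsu and Maleki (2016) and Daskalakis, Tzamos and Zampetakis (2017) treated two normal components with equal proportions. Xu, Hsu and Maleki (2018) and Weinberger and Bresler (2022) allowed unequal proportions with symmetric means, and Kwon et al. (2019) treated two symmetric regressions. For gradient EM with surplus components, Xu, Fazel and Du (2024) handled a single true component, and Zhou et al. (2025) handled well-separated true components; Zhang et al. (2026) examine whether that separation is needed.

For three or more components the prevailing view is negative. Srebro (2007) asked whether the population likelihood can have spurious local maxima. Jin et al. (2016) found such maxima for three normal components on the line, and showed that randomly started EM can fail with high probability. Chen et al. (2024) described the structure of these maxima. In all three papers the fitted proportions are held equal, whereas in applications they are nearly always estimated.

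In this paper we show that estimating the proportions removes the obstruction completely in one dimension. Every wrong fixed point of EM repels in two ways. Two fitted components that share a location move apart, and a light component placed anywhere else gains weight. We deduce convergence from every nondegenerate start. To our knowledge, this is the first global convergence theorem for EM that allows an arbitrary number of true components without separation. We also show that the theorem fails in the plane.

The analysis of fixed points counts sign changes, a classical method of total positivity (Karlin, 1968). It was applied to mixtures by Shaked (1980) and Lindsay and Roeder (1993), and to approximation by exponential sums as described in Braess (1986). We apply it to the gradient function of Lindsay (1983) at the fixed points of EM. A potential function then turns the resulting inequalities into a statement about whole trajectories.

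Section 2 describes the models and the algorithm. Section 3 gives the convergence results, and Section 4 treats sampled data and order selection. Section 5 concludes, and the Appendix contains the proofs.

## 2. Learning a mixture of regressions by EM

### 2.1 Model specification

Subjects $i=1,\dots,n$ are independent and identically distributed. Subject $i$ has responses $Y_i=(Y_{i1},\dots,Y_{im})^T$ and a latent class $u_i$, independent of the covariates, with $P(u_i=k)=\pi_{0k}$ for $k=1,\dots,K_0$. We first consider three models in which class $k$ has a scalar effect $\theta_k$.

* **M1 (continuous responses).** $Y_i\sim N(X_i\beta+\theta_kz,\Sigma)$, where $z$ is a fixed profile with $z^T\Sigma^{-1}z=1$ and $\Sigma$ is any within-subject covariance matrix. Put $S_i=z^T\Sigma^{-1}(Y_i-X_i\beta)$.
* **M2 (counts).** The $Y_{ij}$ are independent Poisson variables with log means $\eta_j+\theta_k$. Put $S_i=\sum_jY_{ij}$.
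* **M3 (binary responses).** $P(Y_i=y)\propto\exp\{\theta_k\sum_jy_j+c(y)\}$, where $c$ is any real function, describing time effects and within-subject association. Put $S_i=\sum_jY_{ij}$.

The common parameters $\beta,\Sigma,\eta_j,c$ are treated as known. Univariate normal location mixtures, Poisson mixtures and binomial mixtures are special cases.

In each model $S_i$ is sufficient, and within a class it has density or mass function
$$f_\mu(x)=h(x)\exp\{\theta x-A(\theta)\},\qquad \mu=A'(\theta).$$
The mean $\mu$ ranges over the interior of $M$, where $M=\mathbb R$, $[0,\infty)$ or $[0,m]$ in the three models. At an endpoint of $M$ we let $f_\mu$ be the point mass there. Then $f_\mu(x)$ is smooth in $\mu$ on all of $M$. Integrals over $x$ are sums in M2 and M3.

For $G=\sum_{k=1}^K\pi_k\delta_{\mu_k}$ write $p_G=\sum_k\pi_kf_{\mu_k}$. The true mixing distribution is $G_0$, and $p_0=p_{G_0}$. The population and sample log-likelihoods are
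$$\ell(G)=E\log p_G(S),\qquad \ell_n(G)=n^{-1}\sum_i\log p_G(S_i).$$

### 2.2 The EM algorithm

Let $\psi_k=\pi_kf_{\mu_k}/p_G$ be the posterior class probabilities. One step of population EM is
$$\pi_k^+=E\psi_k(S),\qquad \mu_k^+=\frac{E\{S\psi_k(S)\}}{E\psi_k(S)}.\tag{2.1}$$
Sample EM replaces expectations by sample means. We call a starting value *admissible* if its weights are positive and its atoms lie in the interior of $M$.

Put $r=p_0/p_G$ and define
$$D_G(\mu)=\int f_\mu(x)r(x)\,dx,\qquad T_G(\mu)=\frac{1}{D_G(\mu)}\int xf_\mu(x)r(x)\,dx .$$
Then (2.1) reads
$$\pi_k^+=\pi_kD_G(\mu_k),\qquad \mu_k^+=T_G(\mu_k).\tag{2.2}$$
The function $T_G$ is the mean function of the exponential family generated by $hr$. It is therefore strictly increasing, preserves the interior of $M$ and fixes its endpoints. In particular, EM never changes the number of distinct atoms in finite time.

A finitely supported $G$ with $\ell(G)>-\infty$ is a *fixed point* if $D_G(\mu)=1$ and $T_G(\mu)=\mu$ at each of its atoms. It is *spurious* if $G\ne G_0$.

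## 3. Convergence properties

We use two conditions.

* **C1.** The true weights are positive, and the true atoms $\mu_{01}<\dots<\mu_{0K_0}$ lie in the interior of $M$.
* **C2.** In model M3, $m\ge 2K_0$.

Condition C1 only says that the order is $K_0$. Condition C2 ensures that $p_G=p_0$ implies $G=G_0$. Convergence of mixing distributions always means weak convergence.

**Theorem 1.** *Assume C1 and C2 in any of the models M1–M3. Let $G^{(t)}$ be the population EM iterates from an admissible starting value. Then $G^{(t)}\to G_0$ if and only if the starting value has at least $K_0$ distinct atoms. In that case $\ell(G^{(t)})\to\ell(G_0)$.*

The order $K_0$ need not be known. If more components are fitted, the surplus ones approach true atoms or lose their weight. Theorem 1 rests on the following description of the wrong fixed points.

**Theorem 2.** *Assume C1 and C2. Let $G$ be a spurious fixed point with $J$ atoms in the interior of $M$. Then:*

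*(a) $J<K_0$, and these atoms lie strictly between $\mu_{01}$ and $\mu_{0K_0}$;*

*(b) $D_G(\mu)>1$ at every $\mu\in M$ that is not an atom of $G$;*

*(c) $T_G'(\mu)>1$ at every atom of $G$.*

*Consequently, for $K\ge K_0$, every local maximizer of $\ell$ over $K$ nonnegative weights summing to one and $K$ interior means is a global maximizer.*

**Remark 1.** Theorems 1 and 2 apply to the one-dimensional mixtures used by Jin et al. (2016). The failures found there disappear when the proportions are updated. The inequalities (b) and (c) may hold with a very small margin, so the theorems are compatible with long plateaus of the likelihood.

We next allow vector class effects. Suppose that $Y_i\sim N(X\beta_k,\Sigma)$ in class $k$, where the common design $X$ has rank $p$. The standardized generalized least squares estimate $S_i$ is sufficient and has law $N(\mu_{0k},I_p)$ in class $k$. The algorithm is again (2.1).

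**Theorem 3.** *Consider mixtures of $N(\mu,I_p)$ distributions with positive true weights and distinct true means.*

*(a) If the true means lie on a line and $K\ge K_0$, every local maximizer of $\ell$ is global.*

*(b) Let $K=K_0=2$, with arbitrary true weights and means. Population EM, started with positive weights, converges to $G_0$ if and only if*
$$(\mu_2^{(0)}-\mu_1^{(0)})^T(\mu_{02}-\mu_{01})\ne0 .$$

*(c) There is a mixture with $p=2$ and $K_0=9$ such that, for every $K\ge9$, the function $\ell$ has a local maximizer that is not global, and EM converges to a wrong distribution from a nonempty open set of starting values.*

Part (b) removes the assumptions of equal weights or symmetric means from the earlier two-component results. Part (c) shows that Theorem 1 cannot be extended to the plane, whatever the amount of overfitting.

## 4. Implementation and order selection

### 4.1 One run for each order

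Fix an upper bound $K\ge K_0$. For each $k\le K$, choose any admissible starting value with $k$ distinct atoms, not depending on the data. Let $G^{(t)}_{n,k}$ be the sample EM iterates, and let $\widehat K$ minimize
$$-2n\,\ell_n\big(G^{(t_n)}_{n,k}\big)+k\,a_n,\qquad k=1,\dots,K.\tag{4.1}$$

**Theorem 4.** *Assume C1 and C2 in any of the models M1–M3.*

*(a) If $k\ge K_0$ and $t_n\to\infty$, then $G^{(t_n)}_{n,k}\to G_0$ in probability.*

*(b) There are constants $t_0$, $C$ and $q<1$, not depending on $n$, such that the following holds with probability tending to one. For all $t\ge t_0$, the parameters of $G^{(t)}_{n,K_0}$ are within $Cq^t$ of the global maximizer of $\ell_n$ over $K_0$-component mixtures.*

*(c) If $t_n/\log n\to\infty$, $a_n/\log n\to\infty$ and $a_n/n\to0$, then $P(\widehat K=K_0)\to1$.*

These statements concern the output of the algorithm. They assume no access to a maximizer and use no restarts.

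### 4.2 General linear mixture regressions

Now let $Y_i\sim N(X_i\beta_k,\Sigma_i)$ in class $k$, where $\beta_1,\dots,\beta_{K_0}\in\mathbb R^p$ are distinct and the class proportions are positive. The number of visits, the design $X_i$ and the known covariance $\Sigma_i$ may vary between subjects. We assume the following.

* **C3.** The triples $(m_i,X_i,\Sigma_i)$ are independent of the classes. The quantities $m_i,X_i,\Sigma_i,\Sigma_i^{-1}$ are bounded, and $X_i$ has rank $p$ with positive probability.

For a subject of full rank, let $b_i$ be the generalized least squares estimate and $V_i=(X_i^T\Sigma_i^{-1}X_i)^{-1}$. Choose $v$ with $P(V_i\preceq vI)>0$, and a unit vector $e$.

1. Keep the subjects with $V_i\preceq vI$. Add independent $N(0,vI-V_i)$ noise to $b_i$, and call the result $\tilde b_i$.
2. Apply Section 4.1 to $S_i=e^T\tilde b_i/\sqrt v$. This gives $\widehat K$, weights, means $\hat\mu_k$ and posterior probabilities $\hat\psi_k$.
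3. Regress $(I-ee^T)\tilde b_i$ on $\hat\psi_1(S_i),\dots,\hat\psi_{\widehat K}(S_i)$ by least squares. Add $\sqrt v\,\hat\mu_ke$ to the $k$th coefficient vector.
4. From these weights and coefficients, run ordinary EM to convergence on the original data of all subjects.

Reduction to one dimension by projection is a standard device for moment methods (Lindsay and Basak, 1993; Kalai, Moitra and Valiant, 2010). Theorem 4 makes it available for EM.

**Corollary 1.** *Assume C3, and take $t_n$ and $a_n$ as in Theorem 4(c). For almost every $e$, we have $P(\widehat K=K_0)\to1$. Up to labelling, the final estimator of the weights and regression coefficients is root-$n$ consistent and asymptotically normal, with covariance equal to the inverse Fisher information.*

## 5. Conclusion

For mixtures with a scalar class effect, we have shown that population EM fails only when it starts with too few distinct components. The same conclusion holds for two normal classes in any dimension, apart from a hyperplane of starting values. It is false for general planar mixtures. The one-dimensional theorem nevertheless gives an EM-based procedure that selects the order and estimates the parameters of a general linear mixture regression from an arbitrary start.

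Our results assume a correctly specified likelihood with known dispersion. They do not cover the quasi-likelihood of Xu, Peng and Huang (2017), or the step in their algorithm that deletes light components. We also give no explicit bound on the time $t_0$ needed to reach the region of geometric convergence. These questions remain open, as does the case of three normal classes whose means are not collinear.

## Appendix. Proofs

Constants $c,C>0$ may change from line to line.

### A.1 Preliminaries

Finite normal and Poisson mixtures are identifiable. In M3 write $f_\mu(x)=h(x)a^xb^{m-x}$, where $a,b\ge0$ depend on $\mu$, and let $(a_k,b_k)$ correspond to $\mu_{0k}$. The function
$$(a+b)^{m-2K_0}\prod_k(ab_k-ba_k)^2$$
is a linear combination of the $f_\mu(x)$. It is nonnegative and vanishes only at the true atoms. So $p_G=p_0$ forces $G$ to be supported on those atoms, and linear independence then gives $G=G_0$.

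We use Descartes' rule for exponential sums (Pólya and Szegő, 1976, Part V). It states that a nonzero sum $\sum_ic_ie^{\lambda_ix}$ with $\lambda_1<\lambda_2<\cdots$ has at most as many real zeros, counted with multiplicity, as the sequence $(c_i)$ has sign changes. The next lemma is also classical.

**Lemma A.1.** *Let $\mathcal L=\prod_{i=1}^s(\partial-\lambda_i)$, where the $\lambda_i$ are real and need not be distinct.*

*(i) A nonzero solution of $\mathcal Lu=0$ has at most $s-1$ real zeros, counted with multiplicity. Hence solutions can take arbitrary values at $s$ distinct points.*

*(ii) If $\mathcal Lu>0$ on $\mathbb R$ and $u$ vanishes at $x_1<\dots<x_s$, then $u$ has the sign of $\prod_i(x-x_i)$ everywhere.*

*Proof.* We have $(\partial-\lambda)u=e^{\lambda x}(e^{-\lambda x}u)'$. By Rolle's theorem, each factor of $\mathcal L$ lowers the number of zeros by at most one. This gives (i) by induction. In (ii) it shows that the $x_i$ are simple and are the only zeros. The function $(\partial-\lambda_1)u$ has $s-1$ zeros below $x_s$, so by induction it is positive on $(x_s,\infty)$. Since $u(x_s)=0$, the function $u$ is positive there too. ∎

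**Lemma A.2.** *Suppose that $G_t\to G_*$ and that $G_*$ has an interior atom. Then $\ell(G_t)\to\ell(G_*)$. Moreover, $D_{G_t}$, $T_{G_t}$ and their first derivatives converge to those of $G_*$, uniformly on compact subsets of $M$. This remains true if the true atoms depend on $t$ and converge to those of $G_0$.*

*Proof.* The function $f_\mu(x)$ is bounded and continuous in $\mu$, so $p_{G_t}\to p_{G_*}$ pointwise. For large $t$, the measure $G_t$ gives mass at least $c$ to a fixed compact subset of the interior of $M$. Hence $p_0/p_{G_t}\le Ce^{C|x|}$. Dominated convergence gives all the claims, because $h$ has exponential moments of every order. ∎

### A.2 Proof of Theorem 2

Since $\ell(G)>-\infty$, we have $J\ge1$. Let $\theta_1,\dots,\theta_J$ be the natural parameters of the interior atoms and $\pi_1,\dots,\pi_J$ their weights. If an endpoint $x$ of $M$ is an atom, then $r(x)=D_G(x)=1$. Let $\mathcal S$ be the support of $S$ with such endpoints removed. On $\mathcal S$ we have $p_0-p_G=hg$, where
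$$g(x)=\sum_{k=1}^{K_0}\pi_{0k}e^{\theta_{0k}x-A(\theta_{0k})}-\sum_{j=1}^J\pi_je^{\theta_jx-A(\theta_j)} .$$
We regard $g$ as a function on $\mathbb R$. Since $p_G\neq p_0$, it does not vanish identically on $\mathcal S$. Define
$$\Lambda(u)=\int u\,h\,(r-1)=\int_{\mathcal S}u\,g\,\frac{h^2}{p_G}.$$
For interior $\mu$ we have $D_G(\mu)-1=e^{-A(\theta)}\Lambda(e^{\theta x})$. The fixed point equations therefore say that $\Lambda$ vanishes on
$$\mathcal U=\operatorname{span}\{e^{\theta_jx},\,xe^{\theta_jx}:j\le J\}.$$

*Step 1: $g$ has exactly $2J$ zeros.* Let $x_1<\dots<x_s$ be the points in the interior of the convex hull of $\mathcal S$ at which $g$ changes sign. At most $J$ coefficients of $g$ are negative, so Descartes' rule gives $s\le2J$.

Suppose that $s<2J$. Apply Lemma A.1(i) to the first $s+1$ entries of the list $\theta_1,\theta_1,\dots,\theta_J,\theta_J$. It gives $u\in\mathcal U$ whose zeros are exactly $x_1,\dots,x_s$, all simple. Then $ug$ has one sign on $\mathcal S$ and is nonzero wherever $g$ is nonzero. Hence $\Lambda(u)\neq0$, a contradiction.

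Thus $s=2J$. The $x_i$ are all the real zeros of $g$, and the coefficients of $g$ change sign $2J$ times. This is possible only if each $\theta_j$ carries a negative coefficient lying between two positive ones. Part (a) follows. The leading coefficient is positive, so
$$g\ \text{ has the sign of }\ \prod_{i=1}^{2J}(x-x_i).\tag{A.1}$$

*Step 2: interior points.* Let $\mathcal L=\prod_j(\partial-\theta_j)^2$, whose kernel is $\mathcal U$. Let $w$ be either $e^{\theta x}$ with $\theta\notin\{\theta_1,\dots,\theta_J\}$, or $x^2e^{\theta_jx}$. In the two cases, respectively,
$$\mathcal Lw=\prod_l(\theta-\theta_l)^2e^{\theta x},\qquad \mathcal Lw=2\prod_{l\ne j}(\theta_j-\theta_l)^2e^{\theta_jx}.$$
Both are positive. Choose $u\in w+\mathcal U$ vanishing at $x_1,\dots,x_{2J}$. By Lemma A.1(ii) and (A.1), $u$ and $g$ have the same sign. Hence
$$\Lambda(w)=\Lambda(u)>0 .$$
The first choice of $w$ gives (b) at interior points. The second shows that, at an interior atom $\mu$, the probability density $f_\mu r$ has a larger second moment than $f_\mu$. The two densities have the same mean, and $T_G'(\mu)$ is the ratio of their variances. This gives (c) at interior atoms.

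*Step 3: endpoints.* Consider the endpoint $0$; the endpoint $m$ is symmetric. By (A.1), $g$ is positive at $\min\mathcal S$. If $0$ is not an atom, this gives $D_G(0)=r(0)>1$. If $0$ is an atom, it gives $r(1)>1=r(0)$. Since $f_\mu(1)=\mu+O(\mu^2)$ and $\sum_{x\ge2}xf_\mu(x)r(x)=O(\mu^2)$, we get $T_G'(0)=r(1)/r(0)>1$.

*Step 4: local maximizers.* Let $V(\mu)$ be the variance of $f_\mu$. Then $T_G(\mu)=\mu+V(\mu)D_G'(\mu)/D_G(\mu)$. The first-order conditions therefore make a local maximizer $G$ a fixed point. Suppose that it is spurious. By (a) it has fewer than $K$ atoms, so one weight is zero or two components of positive weight coincide.

In the first case, move the empty component slightly, so that it is not at an atom. The new parameter is still a local maximizer. But transferring mass to that component increases $\ell$ at rate $D_G(\mu)-1>0$, a contradiction.

In the second case, let $\mu_j=\mu_k=\mu$. By (c), $D_G''(\mu)>0$. Moving the two means to $\mu+\epsilon\pi_k$ and $\mu-\epsilon\pi_j$ changes $\ell$ by
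$$\tfrac12\pi_j\pi_k(\pi_j+\pi_k)D_G''(\mu)\epsilon^2+O(\epsilon^3),$$
which is positive for small $\epsilon$. This is again a contradiction. ∎

### A.3 Proof of Theorem 1

By Jensen's inequality, any output $G$ of an EM step satisfies $\sum_k\pi_k\phi(\mu_k)\le E\phi(S)$ for convex $\phi$. In particular,
$$\sum_k\pi_k\mu_k^2\le ES^2,\qquad \sum_k\pi_ke^{s\mu_k}\le Ee^{sS}\quad(s\in\mathbb R).\tag{A.2}$$

**Lemma A.3.** *The set $\Omega$ of limit points of $G^{(t)}$ is nonempty and compact. Each $G_*\in\Omega$ is a fixed point with $\ell(G_*)=\lim_t\ell(G^{(t)})$. If $G^{(t)}\to G_*$ along a subsequence, then $G^{(t+1)}\to G_*$ along the same subsequence.*

*Proof.* Compactness follows from (A.2). The usual EM inequality is
$$\ell(G^+)-\ell(G)\ge\sum_k\int\pi_k^+f_{\mu_k^+}\log\frac{\pi_k^+f_{\mu_k^+}}{\pi_kf_{\mu_k}} .$$
The left side tends to zero along the trajectory, since $\ell\le\ell(G_0)$. Pinsker's inequality gives
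$$\sum_k\big\|\pi_k^+f_{\mu_k^+}-\pi_kf_{\mu_k}\big\|_1\to0.\tag{A.3}$$
Let $G^{(t)}\to G_*$ along a subsequence. Fatou's lemma gives $\ell(G_*)\ge\ell(G^{(0)})>-\infty$. So $G_*$ has an interior atom, and Lemma A.2 applies.

Pass to a further subsequence on which every weight converges and every mean converges in $[-\infty,\infty]$. By (A.2), a component with positive limiting weight has a finite limiting mean $\mu$. For such a component, (2.2) and (A.3) give $D_{G_*}(\mu)=1$ and $T_{G_*}(\mu)=\mu$. These components carry all the mass in the limit, both before and after the step. This proves the remaining claims. ∎

We now define the potential. Fix an integer $J\ge1$ and a set $E$ of endpoints of $M$, possibly empty. Let $\mathcal C$ be the family of sets $E\cup\{c_1,\dots,c_J\}$ with $c_j\in M$. For $\delta>0$ put
$$\Phi(G)=\inf_{C\in\mathcal C}\int\min\{\operatorname{dist}(\mu,C),\delta\}\,dG(\mu).$$
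The integrands are uniformly bounded and 1-Lipschitz, so $\Phi$ is weakly continuous. For finitely supported $G$ the infimum is attained, and $\Phi(G)=0$ exactly when $G$ is supported on a member of $\mathcal C$.

**Lemma A.4.** *Let $G_*$ be a spurious fixed point with $J$ interior atoms and set of endpoint atoms $E$. Suppose that $T'_{G_*}>1$ at all points of $M$ within distance $2\delta$ of an atom. Let $G_t$ be admissible $K$-component measures that satisfy (A.2), with $\Phi(G_t)>0$, $G_t\to G_*$ and $G_t^+\to G_*$. Then*
$$\Phi(G_t^+)>\Phi(G_t)\quad\text{for all large }t.$$
*In M1 this remains true if the true atoms used in (A.2) and in the EM step depend on $t$ and converge to those of $G_0$.*

*Proof.* It suffices to consider a subsequence on which every mean converges in $[-\infty,\infty]$. We drop the index $t$ and write $T=T_{G_t}$.

Let $C^+$ attain $\Phi(G^+)$. Since $\Phi(G^+)\to\Phi(G_*)=0$, the $J$ free points of $C^+$ converge to the $J$ interior atoms of $G_*$. By Lemma A.2, the set $C=T^{-1}(C^+)$ belongs to $\mathcal C$ for large $t$, and its points converge to the atoms of $G_*$. Also $T'\ge1+c$ within distance $\delta$ of $C$. Put
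$$d_k=\min\{\operatorname{dist}(\mu_k,C),\delta\},\qquad d_k^+=\min\{\operatorname{dist}(\mu_k^+,C^+),\delta\}.$$
Since $T$ is increasing on all of $M$,
$$d_k^+\ge\min\{(1+c)d_k,\delta\}\ge d_k\quad\text{for every }k.\tag{A.4}$$

*Components with a finite limit.* Suppose that $\mu_k\to\mu\in M$. If $\mu$ is an atom of $G_*$, then $d_k\to0$ and $\pi_k^+/\pi_k\to1$. Otherwise $\pi_k^+/\pi_k\to D_{G_*}(\mu)$, which exceeds one by Theorem 2(b). In both cases (A.4) gives, for some $c'>0$ and all large $t$,
$$\pi_k^+d_k^+\ge(1+c')\,\pi_kd_k.\tag{A.5}$$

*Components with an infinite limit.* Suppose that $\mu_k\to+\infty$, which can happen only in M1 and M2. The case $\mu_k\to-\infty$ in M1 is symmetric. We claim that
$$\pi_k=o\{\Phi(G^+)\}.\tag{A.6}$$

Let $\bar\mu$, $\bar\theta$ and $\bar\pi$ be the mean, natural parameter and weight of the largest true atom. By Theorem 2(a), we can fix $b$ strictly between the largest atom of $G_*$ and $\bar\mu$. By (A.4), every component with $\mu_j>b$ has $d_j^+\ge c$.

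For $x\ge b$ and $\mu_j\le b$ we have $f_{\mu_j}(x)\le f_b(x)$. Hence, for $x\ge b$,
$$\sum_{j:\mu_j>b}\psi_j(x)\ge\frac{\pi_kf_{\mu_k}(x)}{f_b(x)+\pi_kf_{\mu_k}(x)}\ge\frac12\min\Big\{1,\frac{\pi_kf_{\mu_k}(x)}{f_b(x)}\Big\}.$$
Integrate this against $p_0\ge\bar\pi f_{\bar\mu}$ over $W=(\mu_k-2,\mu_k-1]$. We obtain
$$\Phi(G^+)\ge c\int_W\min\Big\{f_{\bar\mu},\ \pi_kf_{\mu_k}\frac{f_{\bar\mu}}{f_b}\Big\}.\tag{A.7}$$

Take $s=\theta_k-\bar\theta>0$ in (A.2). The family is stochastically increasing, so $Ee^{sS}\le e^{A(\theta_k)-A(\bar\theta)}$. Thus $\pi_k\le\exp\{-s\mu_k+A(\theta_k)-A(\bar\theta)\}$. For $x\in W$ it follows that
$$f_{\bar\mu}(x)=f_{\mu_k}(x)\,e^{-sx+A(\theta_k)-A(\bar\theta)}\ge\pi_kf_{\mu_k}(x)\,e^{s}.$$
Moreover $f_{\bar\mu}/f_b\ge ce^{c\mu_k}$ on $W$, because $b<\bar\mu$. Substituting into (A.7) gives
$$\frac{\Phi(G^+)}{\pi_k}\ge c\,\min\{e^{\theta_k},e^{c\mu_k}\}\int_Wf_{\mu_k}.$$
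In M1 the integral is a positive constant and $\theta_k=\mu_k$. In M2 it is at least $c\mu_k^{-1/2}$ by Stirling's formula, and $e^{\theta_k}=\mu_k$. In both cases the right side tends to infinity, which proves (A.6).

Combining (A.5) and (A.6),
$$0<\Phi(G)\le\sum_k\pi_kd_k\le\Big\{\frac1{1+c'}+o(1)\Big\}\Phi(G^+).$$
This proves the lemma. All the constants are uniform when the true atoms converge, which gives the last statement. ∎

*Proof of the theorem.* A limit of measures with fewer than $K_0$ atoms has fewer than $K_0$ atoms. This proves necessity.

Now let the start have at least $K_0$ distinct atoms, and suppose that $\lim_t\ell(G^{(t)})<\ell(G_0)$. By Lemma A.3, every member of $\Omega$ is a spurious fixed point.

Choose a member of $\Omega$ that minimizes $2J+|E|$, where $J$ is its number of interior atoms and $E$ is its set of endpoint atoms. Use this pair $(J,E)$ to define $\mathcal C$. Let $\Omega_0$ consist of the members of $\Omega$ that are supported on a set in $\mathcal C$. It is the zero set of $\Phi$ in $\Omega$, for any $\delta$, and so it is compact.

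By minimality, every member of $\Omega_0$ has exactly $J$ interior atoms and has $E$ as its set of endpoint atoms. The atoms therefore vary continuously on $\Omega_0$. By Theorem 2(c), Lemma A.2 and compactness, a single $\delta$ satisfies the hypothesis of Lemma A.4 for all members of $\Omega_0$. Fix this $\delta$.

Every iterate has at least $K_0>J$ distinct interior atoms, so $\Phi(G^{(t)})>0$ for all $t$. On the other hand, $\liminf_t\Phi(G^{(t)})=0$. By taking the first times at which $\Phi$ falls below $1/i$, for $i\to\infty$, we obtain a subsequence on which
$$\Phi(G^{(t+1)})<\Phi(G^{(t)}),\qquad \Phi(G^{(t+1)})\to0 .$$
Pass to a further subsequence with $G^{(t)}\to G_*$. By Lemma A.3, also $G^{(t+1)}\to G_*$, so $G_*\in\Omega_0$. Lemma A.4 gives $\Phi(G^{(t+1)})>\Phi(G^{(t)})$ for large $t$ in this subsequence, a contradiction.

Hence $\ell(G^{(t)})\to\ell(G_0)$. Every limit point then satisfies $p_{G_*}=p_0$, and so equals $G_0$. ∎

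### A.4 Proof of Theorem 3

Lemmas A.2 and A.3 hold for $N(\mu,I_p)$ with the same proofs. In this family $T_G(\mu)=\mu+\nabla\log D_G(\mu)$.

**Part (a).** Take the true line as the first coordinate axis. Let $Z$ and $\zeta_k$ denote the remaining coordinates of $S$ and of $\mu_k$. Then $Z$ is standard normal and independent of the first coordinate of $S$.

At a fixed point, $E\psi_k=\pi_k$ and $E(\psi_kZ)=\pi_k\zeta_k$. We use Gaussian integration by parts, as in Chen et al. (2024) and Xu, Fazel and Du (2024):
$$\sum_k\pi_k\|\zeta_k\|^2=E\Big(Z^T\sum_k\psi_k\zeta_k\Big)=\sum_k\pi_k\|\zeta_k\|^2-E\Big\|\sum_k\psi_k\zeta_k\Big\|^2 .$$
So $\sum_k\pi_k\zeta_kf_{\mu_k}\equiv0$. Normal densities with distinct means are linearly independent, and hence every atom lies on the line.

The ratio $r$ and the function $D_G$ then depend only on the first coordinate, and $G$ is a fixed point of the one-dimensional problem. Step 4 in the proof of Theorem 2 applies, with the perturbations taken parallel to the line.

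**Part (b).** Put $u=\mu_2-\mu_1$ and $\Delta=\mu_{02}-\mu_{01}$. The function $\psi_2$ is an increasing logistic function of $u^TS$. Gaussian integration by parts gives
$$u^+=\frac{\operatorname{cov}(S,\psi_2)}{\pi_1^+\pi_2^+}=a\Delta+bu,\tag{A.8}$$
where
$$a=\frac{\pi_{01}\pi_{02}\{E_2\psi_2-E_1\psi_2\}}{\pi_1^+\pi_2^+},\qquad b=\frac{E(\psi_1\psi_2)}{\pi_1^+\pi_2^+}>0 .$$
Here $E_k$ denotes expectation in true class $k$. The sign of $a$ is that of $u^T\Delta$. If $u^T\Delta=0$ initially, it therefore remains zero, and the iterates cannot converge to $G_0$.

Otherwise, relabel so that $u^T\Delta>0$. By (A.8), the direction $e_t=u_t/\|u_t\|$ moves monotonically along a circular arc towards $\Delta/\|\Delta\|$. It converges to some $e$ with $e^T\Delta>0$.

Suppose that $\lim_t\ell(G^{(t)})<\ell(G_0)$. Consider a limit point with two atoms. It satisfies (A.8) with $u^+=u$ and $a>0$, so $u$ is parallel to $\Delta$. Being a fixed point, it has mean $ES$, so both atoms lie on the true line. Theorem 2(a) shows that it equals $G_0$, which is excluded. Hence $G^{(t)}\to\delta_{ES}$.

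The measure $\delta_{e^TES}$ is a spurious fixed point for the projection of $G_0$ on $e$. Choose $\delta$ for it as in Lemma A.4, with $J=1$ and no endpoint atoms. Let $\bar G_t$ be the projection of $G^{(t)}$ on $e_t$. Then
$$\Phi_t:=\Phi(\bar G_t)=\min(\pi_1,\pi_2)\min(\|u_t\|,\delta)$$
is positive and tends to zero.

The posterior probabilities depend only on $e_t^TS$. So the projection of $G^{(t+1)}$ on $e_t$ is the one-dimensional EM update $\bar G_t^+$, computed under the projection of $G_0$ on $e_t$. Jensen's inequality gives (A.2) for $\bar G_t$ when $t\ge1$. Since $\|u_{t+1}\|\ge|e_t^Tu_{t+1}|$, Lemma A.4 gives
$$\Phi_{t+1}\ge\Phi(\bar G_t^+)>\Phi_t$$
for all large $t$. This contradicts $\Phi_t\to0$.

**Part (c).** Let $R$ be large. Let $G_0$ put mass $1/5$ at the origin and mass $1/10$ at each of the eight points $(\pm4R,\pm3R)$ and $(\pm3R,\pm4R)$. Put $m_0=0$, $m_1=(4R,0)$, $m_2=(0,4R)$, $m_3=-m_1$ and $m_4=-m_2$.

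Each true atom has a unique nearest $m_l$, with a margin of at least $8R^2$ in squared distance. The true atoms assigned to $m_l$ have total mass $1/5$ and barycentre $m_l$.

*A five-component fixed point.* Let $B$ be the set of five-component parameters $\xi$ whose weights are within $1/10$ of $1/5$ and whose $l$th mean is within $1$ of $m_l$. Fix $\xi\in B$ and a true class assigned to $m_l$. In that class, each $\log(\psi_j/\psi_l)$ with $j\ne l$ is normal, with mean at most $-cR^2$ and variance at most $CR^2$. Hence $1-\psi_l$ has expectation at most $e^{-cR^2}$ in that class.

The derivatives of all the $\psi_j$ with respect to $\xi$ are bounded by $C(R+\|S\|)(1-\psi_l)$. So, in $C^1(B)$, the EM map is within $e^{-cR^2}$ of the constant map to $\frac15\sum_l\delta_{m_l}$. For large $R$ it maps $B$ into itself with Lipschitz constant at most $1/2$.

Let $\xi_*$ be its fixed point and $G_*$ the corresponding measure. Since EM increases $\ell$, the point $\xi_*$ maximizes $\ell$ on $B$. By uniqueness, $G_*$ has the symmetries of the square. It has one atom at the origin and four atoms on the axes, at a distance $\rho=4R+O(1)$.

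*The curvature at the origin.* By symmetry $\nabla^2D_{G_*}(0)=\kappa I$, and $\kappa$ has the sign of $E\{\psi_0(S)(\|S\|^2-2)\}$. For standard normal $Z$ we have $E(\|Z\|^2-2)=0$. The central true class therefore contributes
$$-\tfrac15E\big[\{1-\psi_0(Z)\}(\|Z\|^2-2)\big]\le-e^{-2R^2-O(R)} .$$
Indeed, $1-\psi_0\ge1/2$ on $\{Z_1\ge2R+2\}$, while $1-\psi_0\le e^{-8R^2+O(R)}$ on $\{\|Z\|^2<2\}$.

For the true class at $(4R,3R)$, use
$$\psi_0(y)\le\Big(\frac{\psi_0}{\psi_1}\Big)^{1/2}\Big(\frac{\psi_0}{\psi_2}\Big)^{1/4}\le C\exp\Big(-\frac\rho2y_1-\frac\rho4y_2+\frac{3\rho^2}8\Big).$$
A Gaussian integral bounds the contribution of this class by $e^{-5R^2/2+O(R)}$. The other seven classes are symmetric. Hence $\kappa<0$ for large $R$, and we fix such an $R$.

The Jacobian of $T_{G_*}$ at the origin is $(1+\kappa)I$. It is a covariance matrix, so $0<1+\kappa<1$. By continuity there is a ball $U$ about the origin on which $D_G$ is concave and $T_G$ has Lipschitz constant at most some $q<1$, for all $K$-component $G$ near $G_*$.

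*Surplus components.* Consider $K$-component measures $G$ with four components near the outer atoms of $G_*$ and the other $K-4$ in $U$. Let $s$ be the diameter of this central cluster. Let $\bar G$, with parameter $\xi$, be obtained by collapsing the cluster to its barycentre. Suppose that $s$ and $\|\xi-\xi_*\|$ are small. The inequality $\log x\le x-1$ and the concavity of $D_{\bar G}$ on $U$ give
$$\ell(G)-\ell(\bar G)\le\int D_{\bar G}\,d(G-\bar G)\le0 .$$
Thus $\ell(G)\le\ell(G_*)<\ell(G_0)$. Splitting the central weight of $G_*$ among $K-4$ components therefore gives a local maximizer that is not global.

Finally, $|p_G/p_{\bar G}-1|\le Cse^{C\|y\|}$. One EM step therefore satisfies
$$s^+\le qs,\qquad \|\xi^+-\xi_*\|\le\tfrac12\|\xi-\xi_*\|+Cs .$$
For small $\epsilon$, the open set $\{\|\xi-\xi_*\|<\epsilon,\ s<\epsilon/(2C)\}$ is invariant, and every trajectory in it converges to $G_*$. ∎

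### A.5 Proofs of Theorem 4 and Corollary 1

**Theorem 4(a).** On a compact set of admissible parameters, the $\psi_k$ and their derivatives are bounded by polynomials in $|S|$. By the uniform law of large numbers, the sample EM map and its derivative converge uniformly on that set to the population versions, and so does $\ell_n$. For each fixed $t$, the $t$th sample iterate thus converges in probability to the $t$th population iterate.

The sample likelihood increases along EM. Together with Theorem 1, this gives
$$\ell_n\big(G^{(t_n)}_{n,k}\big)\ge\ell_n(G_0)-o_p(1).$$
Compactify the parameter space by allowing infinite means, with density zero. The function $\log p_G(x)$ is upper semicontinuous in the parameters and bounded above, and $\ell$ is maximized only where $G=G_0$. Wald's theorem for near-maximizers (van der Vaart, 1998, Theorem 5.14) gives (a).

**Theorem 4(b).** Label the components in increasing order of their means, an order that EM preserves. At the true parameter, the Jacobian of the population EM map is $I-I_c^{-1}I_o$ (Dempster, Laird and Rubin, 1977). Here $I_c$ and $I_o\preceq I_c$ are the complete-data and observed-data information matrices.

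By Lemma A.1(i) and C2, the functions $f_{\mu_{0k}}$ and $\partial_\mu f_{\mu_{0k}}$ are linearly independent. So $I_o$ is positive definite, and the Jacobian has norm less than one in the norm defined by $I_c$. There is therefore a closed ball $\mathcal B$ about the true parameter that the sample map sends into itself with Lipschitz constant $q<1$, with probability tending to one.

By Theorem 1, some population iterate $t_0$ lies in the interior of $\mathcal B$. The corresponding sample iterate does too, with probability tending to one. The global maximizer of $\ell_n$ is consistent by Wald's theorem, and it is a fixed point of the sample map. It is thus the unique fixed point in $\mathcal B$, which proves (b).

**Theorem 4(c).** By (b) and the condition on $t_n$,
$$n\ell_n\big(G^{(t_n)}_{n,K_0}\big)\ge n\ell_n(G_0)-o_p(1).$$
Mixtures with fewer than $K_0$ atoms stay away from $G_0$. By Wald's argument they lose at least $cn$ in log-likelihood with probability tending to one. Since $a_n=o(n)$, they are not selected.

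After one step, all fitted means lie within the range of the data, and hence in $[-n,n]$ with probability tending to one. Cover this range of means, together with the weights, by $O(n^C)$ cells of side $1/n$. The supremum of $p_G$ over a cell integrates to at most $1+C/n$. The supremum of the likelihood ratio over a cell therefore has expectation at most $e^C$.

Markov's inequality now gives
$$n\ell_n\big(G^{(t_n)}_{n,k}\big)\le n\ell_n(G_0)+O_p(\log n)\qquad\text{for all }k\le K.$$
Since $a_n/\log n\to\infty$, no $k>K_0$ is selected by (4.1). ∎

**Corollary 1.** The selection in step 1 is independent of the class, and $\tilde b_i\sim N(\beta_k,vI)$ in class $k$. For almost every $e$, the numbers $e^T\beta_k$ are distinct. Theorem 4 then shows that $\widehat K$, the weights and the $\hat\mu_k$ are consistent.

Within a class, $(I-ee^T)\tilde b_i$ is independent of $S_i$. With $\psi_k$ the true posterior probabilities given $S_i$, it follows that
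$$E\{(I-ee^T)\tilde b_i\mid S_i\}=\sum_k\psi_k(S_i)\,(I-ee^T)\beta_k .$$
The $\psi_k$ are linearly independent, so the regression in step 3 is consistent.

Under C3, the observed-data information of the full model is positive definite. Indeed, for a subject of full rank, the class densities and their first derivatives in $\beta_k$ are linearly independent. The contraction argument for Theorem 4(b) therefore applies to the full model, on every sufficiently small ball about the true parameter.

The starting value in step 4 lies in such a ball with probability tending to one. The iteration thus converges to a consistent root of the likelihood equations. That root is asymptotically normal with the stated covariance (van der Vaart, 1998, Theorem 5.41). ∎
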